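\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Classifying singular points]{The classification problem for singular points of polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Describing a singular point of a differential equation up to homeomorphism is a basic problem of the qualitative theory. Arnold and Ilyashenko showed that it cannot be solved by algebraic or analytic conditions on jets. This leaves open whether there are complete invariants of some other kind: numbers, countable combinatorial schemes, or global dynamical models. We rule out all of these. We construct a one-parameter family of polynomial vector fields on $\R^8$, with a fixed nondegenerate linear part, in which local topological equivalence is not Borel and is not Borel reducible to the orbit relation of any Polish group action. The proof stores a countable linear order in the digits of the parameter.
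\end{abstract}

\maketitle

\section{Introduction}

The study of a differential equation usually begins at its singular points, and one would like to know what the phase portrait can look like near such a point. In the simplest cases a finite amount of data gives the answer. A hyperbolic singular point is determined up to homeomorphism by the dimension of its stable manifold. An isolated singular point of an analytic field in the plane splits into finitely many sectors, unless the trajectories wind around it \cite{Dum}.

The general problem is harder. Arnold \cite{Arn70} proved that the topological classification of singular points cannot be carried out by algebraic conditions on Taylor coefficients, and Ilyashenko \cite{Ily} proved that analytic conditions do not suffice either. These theorems restrict the way in which an answer may depend on the coefficients. They do not say that there is no answer. One may still hope to attach to each singular point a list of moduli, or an infinite graph, or a dynamical system on a small sphere around the point, from which the local phase portrait can be recovered. Is there any such complete invariant?

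For diffeomorphisms of closed manifolds, the search for complete invariants is Smale's program, and Borel reducibility provides a precise language for it \cite{FG}. In this paper we pose the local problem in the same language and solve it. The answer is negative for polynomial vector fields of bounded degree, and already along one line in the space of such fields. Moreover, the obstruction is of a kind which never occurs for conjugacy on a closed manifold: singular points cannot be classified even if arbitrary homeomorphisms of a compact manifold, taken up to conjugacy, are allowed as invariants.

At first sight a line of polynomial fields seems too small for this. The usual way to defeat a classification is to perform infinitely many independent surgeries, and a polynomial admits none. We get around this with an idea from the work of Rojas and Yampolsky on the logistic family \cite{RY}. They adjust a single real parameter so that one distinguished orbit spells out a prescribed infinite list of code words, separated by markers. We store such a list in the parameter of a vector field. The field multiplies the parameter by $10$ over and over, and each time a marker comes up it makes a tiny fold in a certain function. The code word which follows the marker says where the fold is placed. Homeomorphisms do not see when a fold was made or how large it is. They see only the order in which the folds are arranged, and they see it only near the singular point.

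One convention should be stated now. Our vector fields have real coefficients, and the only requirement on an invariant is that it depend on them in a Borel way. Thus the result is not about algorithms, and it is not affected by giving access to the exact coefficients.

\section{Preliminaries}

\subsection*{Singular points}
Let $X$ and $X'$ be analytic vector fields vanishing at $0\in\R^n$.

\begin{definition}
The fields are \emph{topologically equivalent} at the origin if there is a homeomorphism $\chi:U\to U'$ between open neighborhoods of $0$, with $\chi(0)=0$, which maps the oriented trajectories of $X|_U$ onto those of $X'|_{U'}$. They are \emph{topologically conjugate} at the origin if $\chi$ can be chosen to preserve time.
\end{definition}

We will also consider topological conjugacy of the germs at $0$ of the time-one maps. Conjugacy of the fields implies each of the other two relations.

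\subsection*{Borel reductions}
Let $E$ and $F$ be equivalence relations on Polish spaces. We say that $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $f$ such that
\[
x\mathrel{E}x'\quad\Longleftrightarrow\quad f(x)\mathrel{F}f(x').
\]
In other words, the $F$-class of $f(x)$ is a complete invariant for $E$.

An \emph{orbit relation} is the relation of lying in the same orbit of a Borel action of a Polish group on a Polish space. Equality of real numbers and isomorphism of countable structures are orbit relations. So are conjugacy of homeomorphisms, conjugacy of flows, and ambient homeomorphism of closed subsets, on any fixed compact metric space.

Let $E_1$ be the relation on $(2^\N)^\N$ under which two sequences are equivalent when they agree in all but finitely many terms. We will use the following result \cite{KL}.

\begin{theorem}[Kechris--Louveau]\label{thm:KL}
The relation $E_1$ is not Borel reducible to any orbit relation.
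\end{theorem}

\subsection*{Linear orders}
Let $\LO\subset 2^{\N\times\N}$ be the space of linear orders on $\N=\{0,1,\dots\}$. The second result we need is from \cite{FS}.

\begin{theorem}[Friedman--Stanley]\label{thm:FS}
Isomorphism is not a Borel subset of $\LO\times\LO$. For every countable language, isomorphism of structures with universe $\N$ is Borel reducible to it.
\end{theorem}

The orders with no least element form a $G_\delta$ subset $\LO_0\subset\LO$. The data which our singular points will carry is the following ``germ'' of an order.

\begin{definition}
For $L,L'\in\LO_0$, we write $L\approx L'$ if some nonempty initial segment of $L$ is isomorphic to an initial segment of $L'$.
\end{definition}

\section{Main results}

Our main result realizes the relation $\approx$ exactly, inside one line of polynomial vector fields. We identify $\R^8$ with $\C^4$. The linear part of each field will be $p\mapsto ip$, so the origin is a nondegenerate, and in particular isolated, singular point.

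\begin{theorem}[\bf Main realization theorem]\label{thm:main}
There exist polynomial vector fields $P_0,P_1$ on $\R^8$, with no constant or linear terms, and a continuous map $L\mapsto a(L)$ from $\LO_0$ to $[0,1]$, with the following properties. Put
\[
X_a(p)=ip+P_0(p)+aP_1(p),
\]
and let $a=a(L)$, $a'=a(L')$.
\begin{itemize}
\item[(i)] If $L\approx L'$, then $X_a$ and $X_{a'}$ are topologically conjugate at the origin.
\item[(ii)] If $X_a$ and $X_{a'}$ are topologically equivalent at the origin, or if the germs of their time-one maps are topologically conjugate, then $L\approx L'$.
\end{itemize}
\end{theorem}

We note that the parameters $a(L)$ form a set of measure zero, so the theorem makes no claim about a typical parameter. The degree of $X_a$ is large, and we have not tried to minimize it or the dimension. Our construction does not cover dimensions $3$ to $7$.

The negative solution of the classification problem is a consequence.

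\begin{theorem}[\bf Singular points have no complete invariants]\label{thm:noinv}
For every $n\ge8$ there is a family of polynomial vector fields on $\R^n$, affine in $a\in[0,1]$ and with a fixed invertible linear part at the singular point $0$, such that each of the three local relations of Section 2, viewed as a relation on $[0,1]$, satisfies the following.
\begin{itemize}
\item[(i)] It is not Borel, and isomorphism of countable structures is Borel reducible to it.
\item[(ii)] It is not Borel reducible to any orbit relation.
\end{itemize}
\end{theorem}

Part (i) says that no Borel criterion on the coefficients tells whether two singular points have the same type. Part (ii) excludes numerical invariants, countable structures, and all the other invariants listed before Theorem \ref{thm:KL}.

\section{Related work}

The negative results on the local problem begin with the algebraic and analytic unsolvability theorems of Arnold \cite{Arn70} and Ilyashenko \cite{Ily}. Takens \cite{Tak} showed that topological equivalence of singular points has continuous moduli. Arnold \cite{Arn76} also asked about algorithmic solvability. Recently Korda \cite{Kor} proved that Lyapunov stability of polynomial vector fields is undecidable, and Shevchenko, Liu and Liu \cite{SLL} did the same for global asymptotic stability of homogeneous fields. Stability is nevertheless a Borel property of the coefficients, and all of these theorems are compatible with the existence of complete Borel invariants.

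On the global side, Foreman and Gorodetski \cite{FG} proved that topological conjugacy of $C^\infty$ diffeomorphisms is not Borel, and Peng \cite{Peng} proved that it is not classifiable by countable structures in dimension at least two. Pointing out that the construction of \cite{FG} depends on smooth surgery, Gorodetski asked whether real-analytic diffeomorphisms admit complete invariants and whether their conjugacy is Borel \cite[Question 1.1]{BIRS}. Theorem \ref{thm:noinv} answers the local form of both questions. In the analytic category, the closest earlier result we know is due to Goncharuk \cite{Gon}: analytic flows on the two-torus have no complete numerical Borel invariant for topological equivalence.

Our result differs from these in two ways. It concerns one nondegenerate singular point in a one-parameter polynomial family. Also, its conclusion is false for conjugacy on a closed manifold, which is itself an orbit relation. The new obstruction comes from the freedom to shrink the neighborhood, which discards an uncountable amount of information at each step.

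Several ingredients have earlier sources. Writing a list of self-delimiting blocks into an orbit through the choice of one parameter is the method of \cite{RY}. There the orbit is the critical orbit of a logistic map in a horseshoe, and one observes which words occur. Here it is an orbit of $t\mapsto10t \bmod 1$, and one observes how the words are ordered. Bournez and Pouly \cite{BP} used the digits of a real constant to drive a polynomial differential equation. They need to control one solution, whereas a conjugacy has to account for all solutions. Representing a linear order by small features placed along a curve goes back at least to Kulikov's work on wild knots \cite{Kul}.

\section{Constructing the family}

\subsection*{Writing an order into the parameter}
Fix $L\in\LO_0$. We place the numbers $0,1,2,\dots$ one after another in a binary search tree whose nodes are the words over $\{0,2\}$. To place $j$, start from the empty word. As long as the current word is occupied by some $l$, append $0$ if $j<_Ll$ and $2$ otherwise. Assign $j$ to the first unoccupied word, and call it $w_j$. The words $w_j$ are distinct and $|w_j|\le j$. Define the blocks and the parameter by
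\[
B_j=5\,w_j\,1,\qquad a=a(L)=0.B_0B_1B_2\dots\quad\text{(in base $10$)}.
\]
The map $L\mapsto a(L)$ is continuous. Let $t_n$ be the fractional part of $10^na$, and let $n_j$ be the number of digits which precede $B_j$. Thus the expansion of $t_{n_j}$ starts with $B_j$, and $n_j\ge2j$.

\begin{lemma}[Separation]\label{lem:sep}
The following hold.
\begin{enumerate}
\item $|t_n-t_{n'}|\ge\frac49\,10^{-n-5}$ whenever $n'\ne n$.
\item $\frac12+10^{-n_j/2-2}\le t_{n_j}<0.53$, and $t_n<0.3$ for all other $n$.
\item The map $j\mapsto t_{n_j}$ is increasing with respect to $<_L$, and its infimum is $\frac12$.
\item Suppose $L$ is split into a nonempty initial segment $L^-$ with no greatest element and a nonempty final segment $L^+$ with no least element. Then $\sup_{j\in L^-}t_{n_j}=\inf_{j\in L^+}t_{n_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the first digit of $t_n$ belongs to $B_j$, then $2j\le n$, so the first $(j+2)+(j+3)\le n+5$ digits of $t_n$ contain all of $B_{j+1}$. This block occurs only once in $a$, because $5$ and $1$ occur only at the two ends of a block. Hence $t_n$ and $t_{n'}$ differ in one of the first $n+5$ digits. All digits are at most $5$, which gives (1). Part (2) follows from the form of the blocks.

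At the first place where $w_j1$ and $w_{j'}1$ differ, the symbols $0,1,2$ record whether the element is below, equal to, or above the occupant of the current node. This proves monotonicity in (3). Since $L$ has no least element, all the nodes $00\dots0$ are occupied, and so the infimum is $\frac12$.

For (4), follow the path which appends $2$ at occupants in $L^-$ and $0$ at occupants in $L^+$. An element off this path is either below an element of $L^-$ on the path, or above an element of $L^+$ on the path. Therefore the path contains a cofinal subset of $L^-$ and a coinitial subset of $L^+$, and both are infinite. The numbers $t_{n_j}$ converge along the path.
\end{proof}

\subsection*{A rational model}
Write the points of $\C^4$ as $(z,\xi)$ with $z=(z_0,z_1,z_2)$. Two sets will play a special role, the \emph{axis} and the \emph{cone}:
\[
Z=\{z=0\},\qquad \Sigma=\{|z|^2=3|\xi|^2\}.
\]
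Off the axis put
\[
R=1+\frac{27|\xi|^2}{|z|^2},\qquad \tau=\log_{10}R,\qquad
u=\frac{3z_1\bar z_0}{|z|^2},\qquad v=\frac{3z_2\bar z_0}{|z|^2}.
\]
Thus $\tau=0$ when $\xi=0$, $\tau=1$ on the cone, and $\tau\to\infty$ near $Z\setminus\{0\}$. With $\delta=R^{-3}$ and $\varepsilon=R^{-60}$, define
\begin{equation}\label{eq:kb}
\kappa=\frac{2\varepsilon}{\varepsilon^2+|v-1|^2},\qquad
b=-\frac{R\,\delta^2\im u}{\delta^2+|u+1|^2},\qquad
\Theta=2\pi a\,(R-10^3R^{-2}).
\end{equation}
Note that $\Theta=0$ on the cone. Next, put
\[
\nu=\frac{R-1}{R\ln10},\qquad \vartheta=(R-1)\frac{d\Theta}{dR},\qquad g=-\nu\kappa b,
\]
and let $V_a$ be the vector field
\begin{equation}\label{eq:model}
\begin{aligned}
\dot\xi&=g\,\xi, & \dot z_0&=(g-\tfrac12)z_0,\\
\dot z_1&=(g-\tfrac12-i\vartheta)z_1,\qquad & \dot z_2&=(g-\tfrac12+2\pi i\nu)z_2.
\end{aligned}
\end{equation}
It is rational, regular off $Z$, and affine in $a$. Along its trajectories $\dot R=R-1$, so that $\dot\tau=\nu$ and $\dot\Theta=\vartheta$. Informally, $v$ is a clock, and $\kappa$ is a gate which opens each time the clock passes through $1$. At those moments the phase of $u$ displays the successive numbers $t_n$.

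The system can be integrated. For $\sigma$ in the unit sphere $S^5\subset\C^3$ and $\tau\ge0$, let
\[
T_\tau\sigma=(\sigma_0,\,e^{-i\Theta}\sigma_1,\,e^{2\pi i\tau}\sigma_2),\qquad
G_a(\sigma,\tau)=-\int_1^\tau\kappa b\,d\tau'.
\]
Here $\Theta$ is evaluated at $R=10^\tau$, and the integrand at $R=10^{\tau'}$, $z=T_{\tau'}\sigma$.

\begin{lemma}[Bounded drift]\label{lem:drift}
The function $G_a$ extends continuously to $S^5\times[0,\infty]$. In particular, it is bounded.
\end{lemma}

\begin{proof}
Since $|\im u|\le|u+1|$, we have $|b|\le R\delta/2=R^{-2}/2$. Write $v=|v|e^{i\theta}$, where $\theta=\theta_0+2\pi\tau$. Then
\[
|v-1|^2=(1-|v|)^2+4|v|\sin^2(\theta/2)\ge\sin^2(\theta/2).
\]
On an interval of $\tau$ of length one, $\varepsilon$ changes by a bounded factor. Hence the integral of $\kappa$ over such an interval is bounded, independently of the interval and of $\sigma$. It follows that the integral defining $G_a$ converges uniformly as $\tau\to\infty$.
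\end{proof}

Set $D_a(\sigma)=G_a(\sigma,\infty)$. This function does not change when $\sigma$ is multiplied by a unit scalar. We call a pair $(\sigma,\eta)\in S^5\times\C$ a \emph{label}. For $\ell\ge0$ define
\[
\Lambda_a(\sigma,\eta,\ell)=e^{G_a(\sigma,\tau)}\bigl(\sqrt3\,\ell\,T_\tau\sigma,\ \eta\bigr),
\qquad \tau=\log_{10}\Bigl(1+\frac{9|\eta|^2}{\ell^2}\Bigr),
\]
where for $\ell=0$ this means $(0,e^{D_a(\sigma)}\eta)$. By Lemma \ref{lem:drift}, $\Lambda_a$ is continuous and $|\Lambda_a|$ is comparable to $|\eta|+\ell$. It maps $\{\ell>0\}$ homeomorphically onto $\C^4\setminus Z$, since from a point one recovers $\tau$, then $\sigma$, and then $\eta$ and $\ell$. In these coordinates (\ref{eq:model}) reads
\[
\dot\sigma=0,\qquad\dot\eta=0,\qquad\dot\ell=-\ell/2.
\]
The cone corresponds to $\ell=|\eta|$, where $\Lambda_a=(\sqrt3|\eta|\sigma,\eta)$.

\subsection*{Marking the trajectories}
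Only a few trajectories read the parameter correctly, and we have to make them visible to homeomorphisms. We do this by letting them leave the cone in fans. Put
\[
\zeta(y)=\frac{1+iy}{1-iy},\qquad
N=|z_0|^2+|\xi|^2+|z_1-\zeta(|\xi|^2)z_0|^2+|z_2-z_0|^2,\qquad
\mu=\frac{2z_0\bar\xi}{N}.
\]
The function $N$ vanishes only at the origin. We have $|\mu|\le1$, with equality exactly on
\[
\Gamma=\{\,|z_0|=|\xi|\ne0,\ z_1=\zeta(|\xi|^2)z_0,\ z_2=z_0\,\}\subset\Sigma.
\]
Define a continuous, norm-preserving map of $\C^4$ by $\Psi(0)=0$ and
\[
\Psi(z,\xi)=\bigl(e^{-i\arcsin(\im\mu)}z,\ \xi\bigr).
\]
It fixes the points where $\mu=0$ and preserves each circle $\{(e^{i\theta}z,\xi)\}_\theta$. On such a circle $r=|\mu|$ is constant, and $\Psi$ takes the point with $\mu=re^{i\alpha}$ to the point with $\mu=re^{i\varphi}$, where
\[
\varphi=\alpha-\arcsin(r\sin\alpha).
\]
For $r<1$ this is a diffeomorphism of the circle. For $r=1$ it collapses the arc $|\alpha|\le\pi/2$ to the point $\varphi=0$, and maps the complementary arc bijectively onto the rest of the circle.

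We now compute the image of $V_a$ under $\Psi$ off $Z\cup\Gamma$. Along a trajectory of $V_a$ with $\mu\ne0$, the angle $\alpha$ is constant. Moreover,
\[
e^{i\varphi}-r=e^{i\alpha}\bigl(\sqrt{1-r^2\sin^2\alpha}-r\cos\alpha\bigr),
\]
so $\arg(e^{i\varphi}-r)=\alpha$. Differentiating gives $\dot\varphi\,(1-r\cos\varphi)+\dot r\sin\varphi=0$. We also have $\dot r/r=2g-\frac12-\dot N/N$, where $\dot N$ is the derivative of $N$ along $V_a$. Since $V_a$ and $N$ are invariant under $z\mapsto e^{i\theta}z$, the image of $V_a$ is
\begin{equation}\label{eq:W}
W_a=V_a-\Bigl(2g-\frac12-\frac{\dot N}{N}\Bigr)\frac{\im\mu}{1-\re\mu}\,(iz,0).
\end{equation}
This is also valid on the invariant set $\{\mu=0\}$, where $\Psi$ is the identity.

For $x\in(0,\pi)$, put
\[
\sigma^x=\tfrac1{\sqrt3}(1,e^{ix},1),\qquad \lambda(x)=\tfrac12\ln\tan(x/2).
\]
Note that $\zeta(|\eta|^2)=e^{ix}$ exactly when $\ln|\eta|=\lambda(x)$.

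\begin{definition}
A label is \emph{marked}, with \emph{coordinate} $x\in(0,\pi)$, if it has the form $(e^{i\theta}\sigma^x,\eta)$ with $\ln|\eta|=\lambda(x)$ and $\re(e^{i\theta}\bar\eta)\ge0$.
\end{definition}

These are precisely the labels whose points on the cone lie in the collapsed arcs.

\subsection*{The polynomial field}
Let the circle act on $\C^4$ by scalar multiplication, and on labels by $(\sigma,\eta)\mapsto(e^{i\theta}\sigma,e^{i\theta}\eta)$. Each component of $W_a$ is the corresponding coordinate times a coefficient which is affine in $a$. The coefficients are built from circle-invariant polynomials by arithmetic operations, and we divide only by functions with no zeros in $\{z\ne0,\ \mu\ne1\}$. Hence they have a common denominator $Q$ which is a real invariant polynomial, does not depend on $a$, and is positive on this set (square it if necessary). Define
\begin{equation}\label{eq:X}
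Y_a=|z|^2\bigl(3|\xi|^2-|z|^2\bigr)\,Q\,W_a,\qquad X_a(p)=ip+Y_a(p).
\end{equation}
Then $Y_a=P_0+aP_1$ is polynomial and has no constant or linear terms. It commutes with the circle action. Consequently, the time-$t$ map of $X_a$ is the time-$t$ map of $Y_a$ followed by multiplication by $e^{it}$.

Let $\Pi_a=\Psi\circ\Lambda_a$. We summarize the construction as follows.

\begin{lemma}[Phase portrait]\label{lem:portrait}
The map $\Pi_a:S^5\times\C\times[0,\infty)\to\C^4$ is a continuous surjection which commutes with the circle actions, and $|\Pi_a|$ is comparable to $|\eta|+\ell$. In particular, it is a proper map and a quotient map. Furthermore:
\begin{enumerate}
\item The only identifications made by $\Pi_a$ are these. The points $(\sigma,\eta,0)$ and $(\sigma',\eta',0)$ are identified when $e^{D_a(\sigma)}\eta=e^{D_a(\sigma')}\eta'$. The points $(\sigma,\eta,|\eta|)$ and $(\sigma',\eta,|\eta|)$ are identified when both labels are marked.
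\item The zero set of $Y_a$ is $Z\cup\Sigma$, which is the image of $\{\ell=0\}\cup\{\ell=|\eta|\}$. Off this set, the flow of $Y_a$ preserves the label and moves $\ell$ away from $|\eta|$ with a continuous nonzero speed.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertions and (1) combine the descriptions of $\Lambda_a$ and $\Psi$. Off $Z\cup\Sigma$, the field $W_a$ is $\dot\ell=-\ell/2$ in the coordinates $\Pi_a$. The scalar factor in (\ref{eq:X}) is positive for $0<\ell<|\eta|$ and negative for $\ell>|\eta|$. On $Z\cup\Sigma$, the polynomial field $QW_a$ is multiplied by zero. This gives (2).
\end{proof}

Thus every trajectory of $Y_a$ inside the cone runs from a zero on $\Sigma$ to a zero on $Z$. Every trajectory outside the cone comes from a zero on $\Sigma$, possibly the origin, and leaves all bounded sets. A marked trajectory inside the cone, with coordinate $x$, ends at a point of the axis with $\ln|\xi|=\Phi_a(x)$, where
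\begin{equation}\label{eq:Phi}
\Phi_a(x)=\lambda(x)+D_a(\sigma^x).
\end{equation}
We will show that the type of the singular point is determined by the shape of $\Phi_a$ near $x=0$.

\section{Reading the parameter}

In this section $a=a(L)$, and $C$ denotes various constants independent of $n$ and $x$. Put
\[
\beta_\delta(\psi)=\frac{\delta^2\sin\psi}{\delta^2+2-2\cos\psi},\qquad
\delta_n=10^{-3n},\qquad
x_n=2\pi\bigl(t_n-\tfrac12\bigr)-2\pi a\,10^{3-2n}.
\]

\begin{lemma}[Sampling]\label{lem:sampling}
There are numbers $m_n\to1$ and a $2\pi$-periodic $C^2$ function $e$ such that
\[
D_a(\sigma^x)=e(x)-\sum_{n\ge2}m_n10^n\beta_{\delta_n}(x-x_n).
\]
\end{lemma}

\begin{proof}
For $\sigma=\sigma^x$ we have $v=e^{2\pi i\tau}$ and $u=e^{i(x-\Theta)}$. Hence $\kappa$ depends only on $\tau$, and $b$ equals
\[
F(\tau,x)=R\,\beta_\delta(x-\Theta+\pi).
\]
At $\tau=n$ we have $\Theta-\pi\equiv x_n\pmod{2\pi}$, so $F(n,x)=10^n\beta_{\delta_n}(x-x_n)$. The partial derivatives of $\beta_\delta(\psi)$ of order at most three in $(\delta,\psi)$ are $O(\delta^{-8})$, and $d\Theta/d\tau=O(R)$. Therefore
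\[
\|\partial_\tau F(\tau,\cdot)\|_{C^2}\le CR^{26}.
\]

Let $m_n$ be the integral of $\kappa$ over $|\tau-n|\le\frac12$. On this interval $|v-1|=2|\sin\pi\tau|\ge4|\tau-n|$. Substituting $\tau=n+10^{-60n}\theta$ and using dominated convergence, we get
\[
m_n\longrightarrow\int_{\R}\frac{2\,d\theta}{1+4\pi^2\theta^2}=1.
\]
The inequality $\varepsilon^2+16s^2\ge\varepsilon^{1/2}|4s|^{3/2}$ gives $\kappa\,|\tau-n|\le\varepsilon^{1/2}|\tau-n|^{-1/2}$. Hence
\[
\Bigl\|\int_{n-1/2}^{n+1/2}\kappa\,F(\tau,\cdot)\,d\tau-m_nF(n,\cdot)\Bigr\|_{C^2}
\le C\,10^{26n}\,10^{-30n}.
\]
These errors are summable, and the integral over $[1,\frac32]$ is a smooth function of $x$.
\end{proof}

Each term in the sum is a narrow bump. The next proposition says that the bumps near $x=0$ are exactly those produced by the markers, and that each of them folds the graph of $\Phi_a$ once.

\begin{proposition}\label{prop:folds}
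There exist $j_*\in L$, $x_*\in(0,\pi)$, and pairwise disjoint compact intervals $I_j\subset(0,x_*)$, indexed by $j\le_Lj_*$ and arranged in the order $L$, with the following properties.
\begin{enumerate}
\item On $I_j$ the function $\Phi_a$ has three laps, which are increasing, decreasing and increasing. Each of them is mapped onto the same nondegenerate interval $E_j$.
\item Replace $\Phi_a$ on each $I_j$ by the affine function with the same values at the endpoints. The result $\overline\Phi_a$ is an increasing homeomorphism from $(0,x_*]$ onto a half-line.
\item Each $E_j$ has a neighborhood disjoint from all the others, and $\bigcup E_j$ is unbounded below.
\item For a splitting of $\{j\le_Lj_*\}$ into $L^-$ and $L^+$ as in Lemma \ref{lem:sep}(4), we have $\sup\bigcup_{L^-}E_j=\inf\bigcup_{L^+}E_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_n=10^{-n-5}$ and $J_n=[x_n-d_n,x_n+d_n]$. The second term in $x_n$ is $o(d_n)$, and $2\pi\cdot\frac49>2.7$. By Lemma \ref{lem:sep}, there is therefore $n_*$ such that the intervals $J_n$ with $n\ge n_*$ are pairwise disjoint modulo $2\pi$ and satisfy the following. Those with $n=n_j$ lie in $[10^{-n/2-2},1]$, are arranged in the order $L$, and accumulate at $0$. The others miss $(0,1]$ modulo $2\pi$.

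If the distance from $\psi$ to $2\pi\mathbb Z$ is at least $d$, then $|\beta_\delta^{(k)}(\psi)|\le C\delta^2d^{-1-k}$ for $k=0,1,2$. So outside $J_n$ the $n$-th term in Lemma \ref{lem:sampling} has $C^2$ norm at most $C10^{-2n}$. A direct computation gives
\begin{equation}\label{eq:beta}
\beta_\delta'=f(q):=\frac{1-\gamma q}{(1+q)^2},\qquad\text{where}\quad
q=\frac{2-2\cos\psi}{\delta^2},\quad\gamma=1+\frac{\delta^2}2.
\end{equation}
In particular $\|\beta_\delta'\|_{L^1}\le C\delta$. Hence $\Phi_a$ is locally absolutely continuous, and the series may be differentiated term by term almost everywhere.

Since $\lambda'(x)=1/(2\sin x)\to\infty$ as $x\to0$, we conclude that for small $x$ we have $\Phi_a'\ge1$ almost everywhere outside the intervals $J_n$, $n\geq n_*$. On an interval $J_n$ close to $0$, which forces $n=n_j$ to be large, we can write
\[
\Phi_a(x)=\phi_n(x)-m_n10^n\beta_{\delta_n}(x-x_n),\qquad
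1\le\phi_n'\le C10^{n/2},\quad|\phi_n''|\le C10^n.
\]

We use (\ref{eq:beta}) with $\psi=x-x_n$ and $\delta=\delta_n$. Where $q\ge1$, we have $f\le0$ and so $\Phi_a'\ge1$. Where $q\le\frac12$, we have $f\ge\frac15$ and so $\Phi_a'<0$. On the two remaining intervals,
\[
\frac{df}{dq}=\frac{\gamma(q-1)-2}{(1+q)^3}\le-\frac14,\qquad
\Bigl|\frac{dq}{d\psi}\Bigr|\ge\frac1{\delta_n},
\]
and therefore $|\Phi_a''|\ge m_n10^{4n}/4-C10^n>0$. It follows that $\Phi_a$ has exactly two critical points in $J_n$. They are a maximum to the left of $x_n$ and a minimum to the right, both within $2\delta_n$ of $x_n$. Let $E_j$ be the interval between the two critical values.

Since $|\beta_\delta|\le\delta/2$, the critical values are $\phi_n(x_n)+O(10^{-2n})$. On the other hand,
\[
\pm\bigl(\Phi_a(x_n\pm d_n)-\phi_n(x_n)\bigr)\ge d_n-O(10^{-2n}).
\]
Thus $I_j=J_n\cap\Phi_a^{-1}(E_j)$ is an interval which contains $x_n$, lies in the interior of $J_n$, and satisfies (1).

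Choose $j_*$ so low in $L$ that $n_j\ge n_*$ and all of the above applies for every $j\le_Lj_*$. Let $x_*$ be the right endpoint of $J_{n_{j_*}}$. The lengths of the $E_j$ are summable, so $\overline\Phi_a$ is locally absolutely continuous. Its derivative is positive almost everywhere, and it tends to $-\infty$ at $0$. This proves (2), and (3) follows since $E_j=\overline\Phi_a(I_j)$. Finally, (4) follows from Lemma \ref{lem:sep}(4), because $x_n-2\pi(t_n-\frac12)\to0$, $x_{n_j}\in I_j$, and $\overline\Phi_a$ is continuous.
\end{proof}

Since $D_a$ is bounded, $\Phi_a$ is bounded below on $[y,\pi)$ for every $y>0$. In particular, for all sufficiently negative $s$,
\begin{equation}\label{eq:count}
\#\Phi_a^{-1}(s)\ge2\quad\Longleftrightarrow\quad s\in\bigcup_jE_j.
\end{equation}

\section{Building the conjugacy: proof of Theorem \ref{thm:main}(i)}

Suppose $L\approx L'$. We use primes for the objects associated with $a'=a(L')$. The first step is to match the two folded functions.

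\begin{lemma}[Matching]\label{lem:match}
There exist $y,y'\in(0,\pi)$ and increasing homeomorphisms $H:\R\to\R$ and $h:(0,y]\to(0,y']$ such that
\[
\Phi_{a'}\circ h=H\circ\Phi_a\quad\text{on }(0,y].
\]
\end{lemma}

\begin{proof}
After shrinking the initial segments, we have an isomorphism $\iota$ from a segment $S=\{j\le_Ll\}$ onto $\{j\le_{L'}\iota(l)\}$, where $l\le_Lj_*$ and $\iota(l)\le_{L'}j_*'$. For $j\in S$, let $H$ be the increasing affine map from $E_j$ onto $E'_{\iota(j)}$.

Every other point of $\R$ splits $S$ into a nonempty initial segment $L^-$, indexing the intervals below the point, and its complement $L^+$. Consider the set of points which give a particular splitting. If $L^+$ is empty, it is an open half-line. If $L^+$ is nonempty and has no least element, and $L^-$ has no greatest element, it is a single point by Proposition \ref{prop:folds}(4). Otherwise it is a nondegenerate bounded interval, by Proposition \ref{prop:folds}(3). This interval contains its left endpoint exactly when $L^-$ has no greatest element, and its right endpoint exactly when $L^+$ has no least element. In all cases the set has the same type as its counterpart for $L'$, and we let $H$ be an increasing affine bijection between the two. Then $H$ is an increasing bijection of $\R$, and hence a homeomorphism.

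Let $y$ and $y'$ be the right endpoints of $I_l$ and $I'_{\iota(l)}$. Off the intervals $I_j$, set $h=\overline\Phi_{a'}^{\,-1}\circ H\circ\overline\Phi_a$. On each of the three laps in $I_j$, set $h=\Phi_{a'}^{-1}\circ H\circ\Phi_a$, using the corresponding lap in $I'_{\iota(j)}$. This is an increasing bijection with the required property.
\end{proof}

We next turn $h$ and $H$ into a homeomorphism of labels. Extend $h$ to an increasing homeomorphism of $\R$ which commutes with translation by $2\pi$. For $\sigma\in S^5$ with $\sigma_0\sigma_1\ne0$, put
\[
\tilde\sigma=\bigl(\sigma_0,\ e^{ic\,(h(x)-x)}\sigma_1,\ \sigma_2\bigr),\qquad
x=\arg(\sigma_1\bar\sigma_0),\quad c=\min(1,\sqrt3|\sigma_0|),
\]
and otherwise put $\tilde\sigma=\sigma$. For each $c\in[0,1]$, the map $x\mapsto(1-c)x+ch(x)$ induces a homeomorphism of the circle. So $\sigma\mapsto\tilde\sigma$ is a homeomorphism of $S^5$. It commutes with scalar multiplication and sends $\sigma^x$ to $\sigma^{h(x)}$ for $0<x\le y$.

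Define $k(\sigma,\eta)=(\tilde\sigma,\tilde\eta)$, where $\tilde\eta=0$ if $\eta=0$, and otherwise
\begin{equation}\label{eq:k}
\arg\tilde\eta=\arg\eta,\qquad
\ln|\tilde\eta|+D_{a'}(\tilde\sigma)=H\bigl(\ln|\eta|+D_a(\sigma)\bigr).
\end{equation}
Since $D_a$ and $D_{a'}$ are continuous and bounded, $k$ is a homeomorphism of $S^5\times\C$. It commutes with the circle action. Choose $s_0$ so that $\Phi_a>s_0$ on $[y,\pi)$ and $\Phi_{a'}>H(s_0)$ on $[y',\pi)$. Then $k$ maps
\[
\Omega=\{|\eta|e^{D_a(\sigma)}<e^{s_0}\}\quad\text{onto}\quad
\Omega'=\{|\eta|e^{D_{a'}(\sigma)}<e^{H(s_0)}\}.
\]
A marked label in $\Omega$ has coordinate $x<y$. For such a label, (\ref{eq:k}) and Lemma \ref{lem:match} give
\[
\ln|\tilde\eta|=H(\Phi_a(x))-D_{a'}(\sigma^{h(x)})=\lambda(h(x)).
\]
So its image is marked, with coordinate $h(x)$. Every marked label in $\Omega'$ has coordinate less than $y'$, and therefore arises in this way.

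It remains to transport time. Let
\[
\mathcal U=\{(\sigma,\eta,\ell):(\sigma,\eta)\in\Omega,\ 0\le\ell<|\eta|+1\},
\]
and define $\mathcal U'$ similarly. We define $K:\mathcal U\to\mathcal U'$ by $K(\sigma,\eta,\ell)=(\tilde\sigma,\tilde\eta,\tilde\ell)$, where $\tilde\ell$ is chosen as follows.
\begin{itemize}
\item If $\ell=0$ then $\tilde\ell=0$, and if $\ell=|\eta|$ then $\tilde\ell=|\tilde\eta|$.
\item If $0<\ell<|\eta|$, then the signed time which $Y_{a'}$ takes to go from $|\tilde\eta|/2$ to $\tilde\ell$ equals the signed time which $Y_a$ takes to go from $|\eta|/2$ to $\ell$.
\item If $\ell>|\eta|$, we use the same rule with the reference points $|\tilde\eta|+1$ and $|\eta|+1$.
\end{itemize}
The values $\ell=0$ and $\ell=|\eta|$ correspond to zeros of the field, and are approached only in infinite time. Hence for each label, $\ell\mapsto\tilde\ell$ is an increasing homeomorphism from $[0,|\eta|+1)$ onto $[0,|\tilde\eta|+1)$.

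On the open set where $\ell\notin\{0,|\eta|\}$, the function $\tilde\ell$ is jointly continuous, because the speeds in Lemma \ref{lem:portrait}(2) are continuous and nonzero. Consider any other point $(\sigma,\eta,\ell_0)$. Choose $\ell^-<\ell_0<\ell^+$ close to $\ell_0$ and different from $0$ and $|\eta|$; if $\ell_0=0$, use the lower bound $\tilde\ell\ge0$ in place of $\ell^-$. At nearby points, $\tilde\ell$ lies between its values at $\ell^-$ and $\ell^+$, and these depend continuously on the label. So $K$ is continuous everywhere. The same argument applies to $K^{-1}$.

By (\ref{eq:k}) and the statement about marked labels, $K$ and $K^{-1}$ respect both kinds of identifications in Lemma \ref{lem:portrait}(1). The sets $\mathcal U$ and $\mathcal U'$ are open and are unions of fibers of the quotient maps $\Pi_a$ and $\Pi_{a'}$. Thus $K$ descends to a homeomorphism
\[
\chi:\Pi_a(\mathcal U)\to\Pi_{a'}(\mathcal U')
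\]
between open neighborhoods of the origin. It fixes the origin and conjugates $Y_a$ to $Y_{a'}$. Every step of the construction commutes with the circle action, so $\chi$ also conjugates $X_a$ to $X_{a'}$. \qed

\section{Recovering the order: proof of Theorem \ref{thm:main}(ii)}

We need a description of the intervals $E_j$ in purely topological terms. Call an orbit of the circle action in $(Z\cup\Sigma)\setminus\{0\}$ a \emph{cycle}. On a cycle, the time-one map of $X_a$ is the rotation by one radian, which is minimal. By Lemma \ref{lem:portrait}, every backward orbit converges to a cycle or to the origin. Hence the cycles are exactly the compact minimal sets other than $\{0\}$, both for the flow and for its time-one map.

For distinct cycles $\gamma'$ and $\gamma$, let $\mathcal W_a(\gamma',\gamma)$ be the set of points whose $\alpha$-limit set is $\gamma'$ and whose $\omega$-limit set is $\gamma$. This set is the same for the flow and for the time-one map. It can be nonempty only when $\gamma'\subset\Sigma$ and $\gamma\subset Z$.

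Fix a cycle $\gamma'\subset\Sigma$. If $\gamma'\subset\{\mu=1\}$, then the labels of the trajectories leaving $\gamma'$ are all the marked labels with one particular coordinate $x$, and they form a set homeomorphic to $S^1\times[0,1]$. For any other $\gamma'$ they form a circle. In both cases $|\eta|e^{D_a(\sigma)}$ is constant on these labels. So the trajectories which leave $\gamma'$ inside the cone all tend to the same cycle $\gamma$. The set $\mathcal W_a(\gamma',\gamma)$ is homeomorphic to $S^1\times[0,1]\times\R$ in the first case and to $S^1\times\R$ in the second. Writing $\gamma_s=\{z=0,\ \ln|\xi|=s\}$, we obtain
\begin{equation}\label{eq:dim}
\#\{\gamma':\dim\mathcal W_a(\gamma',\gamma_s)=3\}=\#\Phi_a^{-1}(s).
\end{equation}

Now let $\chi$ be a local topological equivalence between $X_a$ and $X_{a'}$, or a local conjugacy between their time-one maps. By Lemma \ref{lem:drift}, all the sets $\mathcal W_a(\gamma',\gamma_s)$ lie in a ball of radius $Ce^s$ about the origin, and the same holds for $a'$. Thus for very negative $s$ their closures lie in the region where $\chi$, or respectively $\chi^{-1}$, intertwines the two systems. The map $\chi$ takes orbits with compact closure in this region to such orbits, and it preserves their limit sets.

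It follows that $\chi(\gamma_s)$ is a cycle which is the $\omega$-limit set of an orbit outside it. Hence $\chi(\gamma_s)=\gamma_{H(s)}$ for some $H(s)$, and
\[
\chi\bigl(\mathcal W_a(\gamma',\gamma_s)\bigr)=\mathcal W_{a'}\bigl(\chi(\gamma'),\gamma_{H(s)}\bigr).
\]
Applying the same reasoning to $\chi^{-1}$, we see that every nonempty set $\mathcal W_{a'}(\,\cdot\,,\gamma_{H(s)})$ arises in this way. The function $H$ is continuous and injective on a half-line, and $H(s)\to-\infty$ as $s\to-\infty$. So it is an increasing homeomorphism between two half-lines. By (\ref{eq:dim}),
\[
\#\Phi_{a'}^{-1}(H(s))=\#\Phi_a^{-1}(s).
\]
By (\ref{eq:count}), $H$ carries $\bigcup E_j$ onto $\bigcup E_j'$ near $-\infty$. The connected components of these sets are the intervals $E_j$ and $E_j'$, by Proposition \ref{prop:folds}(3), and they are arranged in the orders $L$ and $L'$. Therefore $H$ induces an isomorphism between nonempty initial segments of $L$ and $L'$. \qed

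\section{Singular points have no complete invariants}

To deduce Theorem \ref{thm:noinv}, we show that the germ of one order can remember the tail of a whole sequence of orders.

\begin{lemma}\label{lem:tail}
There is a continuous map $(L_m)_{m\ge0}\mapsto L^*$ from $\LO^\N$ to $\LO_0$ such that $L^*\approx L'^*$ if and only if $L_m\cong L'_m$ for all sufficiently large $m$.
\end{lemma}

\begin{proof}
Let $\mathbf k$ denote the order with $k$ elements. Put
\[
S_m=\Q+(\mathbf{m+3})+\Q,\qquad T(L)=\sum_{j\in L}(\Q+\mathbf2+\Q),
\]
and
\[
L^*=\dots+S_2+T(L_1)+S_1+T(L_0)+S_0.
\]
The underlying countable set does not depend on the sequence. After identifying it with $\N$ once and for all, we obtain a continuous map into $\LO_0$.

If $L_m\cong L_m'$ for $m\ge m_0$, then the initial segments ending with $S_{m_0}$ are isomorphic. For the converse, note that the maximal finite intervals of $L^*$ with more than one point are exactly the displayed finite summands. For large $m$, an isomorphism of nonempty initial segments must therefore take the summand of size $m+3$ to the summand of the same size. The summands of size two lying between those of sizes $m+4$ and $m+3$ are ordered as $L_m$. Hence $L_m\cong L_m'$.
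\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noinv}]
For $n=8$ we take the family $X_a$. For $n>8$ we take its product with the field $\dot w=w$ on $\R^{n-8}$. Theorem \ref{thm:main} remains true for the product. Indeed, the conjugacy in (i) extends by the identity in $w$, and the proof of (ii) uses only bounded orbits, all of which lie in $\{w=0\}$.

Let $\sim$ be any of the three local relations on $[0,1]$. By Theorem \ref{thm:main} and Lemma \ref{lem:tail},
\[
a(L^*)\sim a(L'^*)\quad\Longleftrightarrow\quad L_m\cong L'_m\ \text{ for all large }m.
\]
Using constant sequences, we obtain a continuous reduction of isomorphism on $\LO$ to $\sim$. Part (i) now follows from Theorem \ref{thm:FS}.

Equality on $2^\N$ is Borel reducible to isomorphism of countable structures: use countably many unary predicates, each of them either empty or full. By Theorem \ref{thm:FS}, there is thus a Borel map $f:2^\N\to\LO$ which sends distinct points to non-isomorphic orders. Applying $f$ to each term of a sequence gives a Borel reduction of $E_1$ to $\sim$. If $\sim$ were Borel reducible to an orbit relation, then so would be $E_1$, which contradicts Theorem \ref{thm:KL}. This proves (ii).
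\end{proof}

\end{document}
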